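\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\overline H}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}

\title{The least rank of a map in a stable homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary: 58C25; Secondary: 55Q45, 55P91, 55P65}
\keywords{Sard theorem, rank of the derivative, stable homotopy groups, norm}

\begin{abstract}
To every element $\alpha$ of a stable homotopy group $\pi_d^s$, $d\ge1$, we attach an integer $e(\alpha)\ge0$, defined through the equivariant square of the Eilenberg--MacLane spectrum. If $e(\alpha)>0$ and $n$ is large, the least rank of the derivative of a $C^1$, or Lipschitz, map $\Sph^{n+d}\to\Sph^n$ in the class $\alpha$ is exactly $\lfloor (n+e(\alpha))/2\rfloor$. If $e(\alpha)=0$, it is at most $n/3+O(1)$. For example, for large $n$ the least rank of an essential map $\Sph^{n+2}\to\Sph^n$ is $\lfloor n/2\rfloor+1$.
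\end{abstract}

\maketitle

\section{Introduction}

By Sard's theorem \cite{sard}, a smooth map $f:\Sph^m\to\Sph^n$ with $\rank df<n$ everywhere omits a point, and so it is homotopic to a constant. For $C^1$ maps both conclusions fail. Kaufman \cite{kaufman} mapped a cube onto a square with rank at most one. Wenger and Young \cite{WY} used his idea to build Lipschitz extensions of low rank. Goldstein, Haj\l{}asz and Pankka \cite{GHP} then found, for each $n\ge4$, an essential $C^1$ map $\Sph^{n+1}\to\Sph^n$ of rank less than $n$.

Let $d\ge1$ and $n\ge d+2$, so that $\pi_{n+d}(\Sph^n)$ is the stable group $\pi_d^s$. For $\alpha\in\pi_d^s$, let $r_n(\alpha)$ be the least $k$ such that $\alpha$ contains a $C^1$ map $\Sph^{n+d}\to\Sph^n$ with $\rank df\le k$ everywhere. Guth \cite[Section 13]{guth} asked what the rank of a map says about its homotopy class. In the stable range his problem takes the following form.

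\medskip
\noindent{\sc Question.} \emph{What is $r_n(\alpha)$?}
\medskip

The construction in \cite{GHP} gives $r_n(\alpha)\le n-1$. Guth proved $r_n(\alpha)\ge\lfloor(n+d+1)/2\rfloor$ when $\alpha$ is detected by a Steenrod square, which can happen only for $d=1,3,7$. For the Hopf class $\eta\in\pi_1^s$ he conjectured that $r_n(\eta)=\lfloor(n+3)/2\rfloor$; see \cite[Conjectures 1 and 2]{GHP}. For $\eta^2$, the nonzero element of $\pi_2^s$, we know of no published lower bound that grows with $n$.

We answer the question, for every $\alpha$, throughout the range above $n/3+O(1)$. The answer involves an integer $e(\alpha)\in\{0,\dots,d+2\}$, which is defined in Section~\ref{sec:norm} by homotopy theory alone.

\begin{theorem}\label{main}
For each $d\ge1$ there is a constant $C$ such that the following holds for all $\alpha\in\pi_d^s$ and all $n\ge C$.
\begin{itemize}
\item[(a)] If $e(\alpha)>0$, then
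$$
r_n(\alpha)=\left\lfloor\frac{n+e(\alpha)}{2}\right\rfloor,
$$
and no Lipschitz map in the class $\alpha$ has smaller rank almost everywhere.
\item[(b)] If $e(\alpha)=0$, then $r_n(\alpha)\le n/3+C$.
\end{itemize}
\end{theorem}

The equality $e(\alpha)=0$ says that $\alpha$ is a \emph{symmetric} product of two homologically trivial maps. Precisely, it says that there are a finite spectrum $\Phi$ with cells in positive dimensions, a map $\eps:\Phi\to\Sph^0$, and a stable $\mathbb Z/2$-equivariant map $\Sph^d\to\Phi\wedge\Phi$ whose composition with $\eps\wedge\eps$ is equivariantly homotopic to $\alpha$. Here the group swaps the two factors and acts trivially on the spheres. In general, $e(\alpha)$ measures how far $\alpha$ is from having such a factorization.

Evaluating the invariant gives the following.

\begin{theorem}\label{values}
For all sufficiently large $n$:
\begin{itemize}
\item[(a)] $r_n(\eta^2)=\lfloor n/2\rfloor+1$;
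\item[(b)] $r_n(\eta)=\lfloor(n+3)/2\rfloor$;
\item[(c)] $r_n(\alpha)=\lfloor(n+1)/2\rfloor$ if $\alpha$ has odd order and is detected by a Steenrod reduced power;
\item[(d)] $r_n(\beta\gamma)\le n/3+C$ if $\beta,\gamma$ have positive degrees and $\gamma$ has odd order, where $C$ depends only on the degrees.
\end{itemize}
\end{theorem}

Part (b) is the value conjectured by Guth. Part (d) applies, for instance, to the element $\alpha_1\beta_1$ of order $3$ in $\pi_{13}^s$. It is instructive to compare (a) with (d). The class $\eta^2$ is also a product, and no primary cohomology operation detects it. Nevertheless its rank stays near $n/2$, because it is not a symmetric product.

We do not determine $r_n(\alpha)$ when $e(\alpha)=0$, and we do not estimate the constant $C$.

Theorem~\ref{main} follows from two statements with matching thresholds.

\begin{theorem}\label{lower}
Let $d\ge1$ and $d+2\le k<n$. If $\alpha\in\pi_d^s$ contains a Lipschitz map $\Sph^{n+d}\to\Sph^n$ of rank at most $k$ almost everywhere, then
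\begin{equation}\label{criterion}
e(\alpha)\le\max\{0,\,2k+1-n\}.
\end{equation}
\end{theorem}

\begin{theorem}\label{upper}
For each $d\ge1$ there is a constant $C$ with this property. If $n\ge C$, $(n+C)/3\le k<n$, and $\alpha\in\pi_d^s$ satisfies \eqref{criterion}, then $\alpha$ contains a $C^1$ map $\Sph^{n+d}\to\Sph^n$ of rank at most $k$ everywhere.
\end{theorem}

Indeed, if $e(\alpha)>0$, the least $k$ satisfying \eqref{criterion} is $\lfloor(n+e(\alpha))/2\rfloor$. If $e(\alpha)=0$, every $k$ satisfies it.

Several ideas in the proofs come from earlier work. Guth \cite{guth} was the first to bound the rank by studying $f\times f$ together with the swap of the factors. Our version uses the deleted product of a skeleton, as in van Kampen's obstruction \cite{vK}, and the norm of Hill, Hopkins and Ravenel \cite{HHR}. The self-similar filling in Lemma~\ref{kaufman} is the construction of \cite{kaufman,WY,GHP}, and the iteration of a cellular subdivision map appears in \cite{WY2}. Recovering a space from a spectrum with a diagonal is a known method in the metastable range; see Klein \cite{klein}. Our task is to do this compatibly with subdivision, and to identify the obstruction with the one arising in Theorem~\ref{lower}. Computations close to Lemma~\ref{eta}, with coefficients modulo $2$, appear in \cite{MSZ}.

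Section~\ref{sec:norm} defines $e(\alpha)$ and deduces Theorem~\ref{values} from Theorem~\ref{main}. Section~\ref{sec:lower} proves Theorem~\ref{lower}. Section~\ref{sec:models} turns a self-similar cell complex into $C^1$ maps of low rank. In Section~\ref{sec:upper} we build such a complex and prove Theorem~\ref{upper}.

Diagrams of spectra are understood in the $\infty$-categorical sense: they commute up to specified coherent homotopies, and limits and colimits are homotopy limits and colimits. We write $\bS$ for the sphere spectrum and $H$ for the integral Eilenberg--MacLane spectrum. We often identify a pointed space with its suspension spectrum. A spectrum is $q$-connected if its homotopy groups vanish in degrees at most $q$. A map of spectra is $q$-connected if its cofiber is.

\section{The norm and the invariant $e$}\label{sec:norm}

Let $G=\mathbb Z/2$ and let $\sigma$ be its sign representation. The unit sphere and the one-point compactification of $c\sigma$ fit in a cofiber sequence
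$$
S(c\sigma)_+\to S^0\xrightarrow{\ a^c\ }S^{c\sigma}.
$$

We recall the norm from \cite{HHR}. It is a symmetric monoidal functor $N$ from spectra to genuine $G$-spectra, and it commutes with filtered colimits. It sends a pointed space $A$ to $A\wedge A$ with the swap action. The underlying spectrum of $NX$ is $X\wedge X$, and its geometric fixed points are $X$. Put
$$
D_cX=(S^{c\sigma}\wedge NX)_{hG},\qquad DX=D_0X.
$$
There are natural cofiber sequences
\begin{gather}
D_cX\to(S^{c\sigma}\wedge NX)^G\to X,\label{isotropy}\\
\Sigma^cX\wedge X\to D_cX\xrightarrow{\ a\ }D_{c+1}X.\label{transfer}
\end{gather}
We call the second map in \eqref{isotropy} the \emph{geometric part}.

An \emph{augmented spectrum} is a spectrum $X$ with a map $\eps:X\to\bS$. We denote the fiber of $\eps$ by $\widetilde X$. Let $P(X)$ be the pullback of the $G$-spectra
$$
\bS\longrightarrow\bS\times\bS\longleftarrow X\times X,
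$$
where the products are coinduced. Thus lifting an equivariant map from $\bS$ to $P(X)$ is the same as lifting the underlying nonequivariant map from $\bS$ to $X$. The maps $N\eps$ and $1\wedge\eps$ give a fiber sequence
\begin{equation}\label{NP}
N\widetilde X\to NX\to P(X),
\end{equation}
as one checks on underlying spectra and on geometric fixed points.

Regard $\eps$ as an equivariant map for the trivial action. The identity of $X$ lifts it to a map $\lambda:X\to P(X)^G$. Compose $\lambda$ with the boundary map of \eqref{NP}. The geometric part of the result is $X\to\bS\to\Sigma\widetilde X$, which is canonically null. By \eqref{isotropy} we obtain a natural map
$$
\theta_X:X\longrightarrow\Sigma D\widetilde X .
$$

Let $\bH\to\bS$ be the fiber of the unit $\bS\to H$. For $X=\bH$ we have $\widetilde X=\Sigma^{-1}H$, and $\pi_d\bH=\pi_d^s$ for $d\ge1$. Hence $\theta_{\bH}$ defines a homomorphism
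$$
\theta:\pi_d^s\longrightarrow\pi_{d-1}D(\Sigma^{-1}H).
$$
We define \emph{$e(\alpha)$ to be the least $c\ge0$ such that $a^c\theta(\alpha)=0$ in $\pi_{d-1}D_c(\Sigma^{-1}H)$}. The spectrum $D_c(\Sigma^{-1}H)$ is $(c-3)$-connected, so $e(\alpha)\le d+2$.

\begin{lemma}\label{lifts}
We have $e(\alpha)\le c$ if and only if $a^c\lambda(\alpha)\in\pi_d^G(S^{c\sigma}\wedge P(\bH))$ lifts to $\pi_d^G(S^{c\sigma}\wedge N\bH)$. For $c\ne d+1$, this holds if and only if $a^c\alpha\in\pi_d^G(S^{c\sigma})$ lifts to that group.
\end{lemma}

\begin{proof}
Since $\pi_d\Sigma^{-1}H=0$, the first map in \eqref{isotropy} is injective on $\pi_{d-1}$ for $X=\Sigma^{-1}H$. The first claim now follows from \eqref{NP}. The fiber of $P(\bH)\to\bS$ is coinduced from $\Sigma^{-1}H$. So the kernel of $\pi_d^G(S^{c\sigma}\wedge P(\bH))\to\pi_d^G(S^{c\sigma})$ is a quotient of $\pi_d\Sigma^{c-1}H$, which vanishes for $c\ne d+1$.
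\end{proof}

The spectrum $\bH$ has a cell structure with finitely many cells in each dimension, all of positive dimension. Passing to a finite skeleton, the case $c=0$ gives the description in the Introduction.

\begin{lemma}\label{rules}
Let $\alpha$ and $\beta$ be stable classes of positive degree.
\begin{itemize}
\item[(a)] $e(\beta\alpha)\le\max\{0,e(\alpha)-1\}$.
\item[(b)] If $\alpha$ has odd order, then $e(\alpha)\le1$.
\item[(c)] If a Steenrod operation detects $\alpha$, then $e(\alpha)\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $a^{c+1}\theta(\alpha)=0$. By \eqref{transfer}, $a^c\theta(\alpha)$ comes from the homotopy of an $H$-module, on which $\beta$ acts as zero. Since $\theta(\beta\alpha)=\beta\theta(\alpha)$, this proves (a).

After inverting $2$, the map $X\wedge X\to DX$ is onto on homotopy groups. This proves (b).

If $e(\alpha)=0$, then $\alpha$ factors through $\bH\wedge\bH\to\bH\to\bS$. Both maps vanish in cohomology modulo every prime, so $\alpha$ has Adams filtration at least two. This proves (c).
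\end{proof}

\begin{lemma}\label{eta}
$e(\eta^2)=2$ and $e(\eta)=3$.
\end{lemma}

\begin{proof}
We know that $e(\eta)\le3$. By Lemma~\ref{rules}(a) it suffices to prove $e(\eta^2)\ge2$.

Suppose that $e(\eta^2)\le1$, and let $Y$ be the cofiber of $N\bH\to\bS$. By Lemma~\ref{lifts}, $a$ kills the image of $\eta^2$ in $\pi_2^GY$. This image is therefore the transfer of an element of $\pi_2Y$. The unit $\bS\to NH$ factors through $Y$. Nonequivariantly, the map $Y\to H\wedge H$ factors through $\bS\wedge H$, and $\pi_2H=0$. Hence $\eta^2$ maps to zero in $\pi_2^GNH$. We show that it does not.

The class $y=a\cdot N\eta\in\pi_1^G\bS$ has geometric part $\eta$ and is nonequivariantly trivial. It maps to zero in $\pi_1^GNH$, because $\eta$ maps to zero in $H$. By \eqref{isotropy}, $\eta-y$ comes from an element $x\in\pi_1D\bS$. Then $\eta^2$ and $\eta x$ have the same image in $\pi_2^GNH$.

Let $u:D\bS\to\bS^G\to\bS$ forget the action, so that $u(\eta x)=\eta^2\ne0$. On the bottom cell $\bS\to D\bS$ the map $u$ is multiplication by $2$, and $2\pi_2^s=0$. So $\eta x$ does not come from the bottom cell, and it is nonzero in $\pi_2$ of the pushout $D\bS\cup_{\bS}H$.

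This pushout maps to $DH$ with cofiber $D(H/\bS)$, which is $3$-connected. Finally, $\pi_2DH\to\pi_2^GNH$ is injective because $\pi_3H=0$. Thus the image of $\eta x$ is nonzero, a contradiction.
\end{proof}

Theorem~\ref{values} follows from Theorem~\ref{main} and Lemmas~\ref{rules} and~\ref{eta}.

We need one more property of $\theta_X$. Let $T(X)$ be its fiber, and let $\Omega_1^\infty X$ be the space of maps $z:\bS\to X$ of augmented spectra. Since $T(\bS)=\bS$, the rule $z\mapsto T(z)$ defines a natural map over $X$,
$$
\nu:\Sigma^\infty_+\Omega_1^\infty X\longrightarrow T(X).
$$

\begin{lemma}\label{quadratic}
If $X=\bS\oplus Y$, where $Y$ is $(k-1)$-connected and $k\ge1$, then $\nu$ is $3k$-connected.
\end{lemma}

\begin{proof}
The Taylor tower of $Y\mapsto\Sigma_+^\infty\Omega^\infty Y$ has layers $\bS,Y,DY,\dots$, and the map to its quadratic stage is $3k$-connected \cite{goodwillie,AK}. The functor $Y\mapsto T(\bS\oplus Y)$ is quadratic, with layers $\bS,Y,DY$. As $\nu$ is a map over $X$, it is an equivalence on the first two layers.

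The third can be tested on the second cross effect. By the definition of $\theta_X$, there is a natural map $T(X)\to(NX)^G$ which is an equivalence on second cross effects and sends $\nu(z)$ to $Nz$. For $Y=Y_1\oplus Y_2$ and $z=1+y_1+y_2$, the cross term of $Nz$ is $y_1\wedge y_2$. This is the map that identifies the second derivative of $\Sigma^\infty\Omega^\infty$ with $Y_1\wedge Y_2$.
\end{proof}

\section{Proof of Theorem~\ref{lower}}\label{sec:lower}

Put $m=n+d$, $p=n-k-1$ and $c=\max\{0,2k+1-n\}$. Then
\begin{equation}\label{pc}
n-c\le2p+1.
\end{equation}
Let $f:\Sph^m\to\Sph^n=\R^n\cup\{\infty\}$ be as in the theorem, with $\infty$ the image of the base point. In this section $|\cdot|$ is the maximum norm, and $|\infty|=\infty$.

Let $L\subset\R^n$ be the $p$-skeleton of the unit cubical grid. Let $\Gamma\subset\R^n\times\R^n$ be the union of all products of two disjoint closed faces of the grid, with $G$ swapping the factors. Put
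$$
\Gamma_1=\Gamma\cap(L\times\R^n),\qquad
\Gamma_2=\Gamma\cap(\R^n\times L),\qquad
\Gamma_{12}=\Gamma_1\cap\Gamma_2.
$$
We have $|y-y'|\ge1$ on $\Gamma$. The faces disjoint from a given face fill the complement of an open box. Hence the direction of $y-y'$ gives an equivariant equivalence $\Gamma\simeq S(n\sigma)$, and also an equivalence $\Gamma_1\simeq L\times\Sph^{n-1}$.

\medskip
\noindent\emph{Step 1: a lift with small support.}
Let $\kappa:\R^n\cup\{\infty\}\to\Sph^n$ be the degree one map that collapses the complement of $(-1/4,1/4)^n$. Define $\varphi(x,y)=\kappa(f(x)-y)$ for $x\in\Sph^m$ and $y\in\R^n$. Choose a locally finite triangulation of $\Sph^m\times L$ by smooth simplices, each contained in the product of $\Sph^m$ with a face. If it is fine enough, there is a subcomplex $B$ with
$$
\{|f(x)-y|\ge1/2\}\subset B\subset\{|f(x)-y|>1/4\}.
$$
Then $\varphi$ is defined on $\Xi=(\Sph^m\times L)/B$. We claim that it vanishes on $H^n(\Sph^n;\mathbb Z)$.

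If $g$ is a smooth map of a simplex into $\Sph^m$, then $f\circ g$ has rank at most $k$ almost everywhere. Indeed, by Fubini's theorem this holds for $f\circ\varrho\circ g$ and almost every rotation $\varrho$, and the minors converge weakly as $\varrho\to\id$. So on each $n$-simplex the map $f(x)-y$ has rank at most $k+p<n$ almost everywhere, where it is finite. By the area formula its image is a null set.

Consequently $\varphi$ omits a point on the $n$-skeleton of $\Xi$, and the claim follows. We can therefore lift $\varphi$ to a stable map
$$
\psi:\Xi\longrightarrow\Sph^n\wedge\bH .
$$
This is the only place where the rank is used.

\medskip
\noindent\emph{Step 2: squaring.}
Since $m>n$, for any pointed CW complex $A$ the lifts to $\Sph^n\wedge\bH$ of a map $\Sph^m\wedge A\to\Sph^n$ form a contractible space. So the pullback of $\psi$ to $\Sph^m\wedge L_+$ extends to a lift $\psi_0$ of $\varphi$ over $\Sph^m\wedge\R^n_+$. Using the diagonal of $\Sph^m$, we regard $N\psi_0$ as an equivariant map on $\Sph^m\wedge\R^{2n}_+$.

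Over $L\times L$ it factors through the map
$$
(x,y,y')\longmapsto(x,y)\wedge(x,y')\in\Xi\wedge\Xi.
$$
This map is constant when $(y,y')\in\Gamma_{12}$, because $f(x)$ cannot be at distance less than $1/2$ from both $y$ and $y'$. We obtain an equivariant map
$$
\Psi:\Sph^m\wedge(\R^{2n}/\Gamma_{12})\longrightarrow N\Sph^n\wedge N\bH
$$
which lifts $\varphi(x,y)\wedge\varphi(x,y')$.

The latter map is defined on $\Sph^m\wedge(\R^{2n}/\Gamma)$. The antidiagonal $y'=-y$ identifies $\R^{2n}/\Gamma$ with $S^{n\sigma}$. The linear map $(w,y)\mapsto(w-y,w+y)$ identifies $\Sph^n\wedge S^{n\sigma}$ with $N\Sph^n$. Under these identifications $\varphi\wedge\varphi$ becomes $f\wedge\id$, that is, $\alpha\wedge\id$.

\medskip
\noindent\emph{Step 3: the image of $\Psi$ in $N\Sph^n\wedge P(\bH)$ is the restriction of $\lambda(\alpha)\wedge\id$.}
These are two lifts of the same map to $N\Sph^n$. By the definition of $P(\bH)$, it suffices to compare the corresponding nonequivariant lifts to $\Sph^{2n}\wedge\bH$.

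Both extend over $\Sph^m\wedge(\R^{2n}/\Gamma_1)$. For the second this is clear. For the first, repeat Step 2 with $\psi(x,y)\wedge\varphi(x,y')$, which is defined for all $y'\in\R^n$. The two extensions differ by an element of
$$
\widetilde H^{2n-1}\bigl(\Sph^m\wedge(\R^{2n}/\Gamma_1)\bigr)
=\widetilde H^{\,n-d-2}(L\times\Sph^{n-1}).
$$
Up to homotopy, $L$ is a wedge of $p$-spheres, and $p<n-d-2<n-1$ because $k\ge d+2$. So this group is zero.

\medskip
\noindent\emph{Step 4: a stable section.}
We claim that the inclusion $S((n-c)\sigma)_+\to S(n\sigma)_+\simeq\Gamma_+$ lifts, stably and equivariantly, to $(\Gamma_{12})_+$. Let $Y$ be the pullback of the spectra
$$
(\Gamma_1)_+\longrightarrow\Gamma_+\longleftarrow(\Gamma_2)_+,
$$
with $G$ interchanging the outer terms. An equivariant section of $Y\to\Gamma_+$ is the same as a nonequivariant section of $(\Gamma_1)_+\to\Gamma_+$. One exists, since the fiber of $\Gamma_1$ over a vertex of $L$ maps to $\Gamma$ by a homotopy equivalence.

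The fiber of $(\Gamma_{12})_+\to Y$ is $\Sigma^{-2}\bigl(\Gamma/(\Gamma_1\cup\Gamma_2)\bigr)$. The cells of $\Gamma/(\Gamma_1\cup\Gamma_2)$, apart from the base point, have dimension at least $2p+2$. Hence this fiber is $(2p-1)$-connected. By \eqref{pc}, $S((n-c)\sigma)$ is a free $G$-complex of dimension at most $2p$. The claim follows by induction on its cells.

Taking cofibers of the maps to $S^0$, we get a stable equivariant map $S^{(n-c)\sigma}\to\R^{2n}/\Gamma_{12}$ that lifts $a^c:S^{(n-c)\sigma}\to S^{n\sigma}$. Composing it with $\Psi$ gives an element of $\pi_d^G(S^{c\sigma}\wedge N\bH)$. By Step 3, this element lifts $a^c\lambda(\alpha)$. Lemma~\ref{lifts} yields $e(\alpha)\le c$.\hfill$\Box$

\section{Self-similar models}\label{sec:models}

Fix $2\le k<n$ and an integer $q_0$. Choose an integer $R\ge2$ so large that, whenever $j<q\le q_0$, the open unit ball of $\R^q$ contains $R^j$ disjoint closed balls of radius $2/R$.

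A \emph{cubical complex} $K$ is a finite union of faces, of dimension at most $n$, of an axis-parallel grid in a Euclidean space. Each $j$-face is identified with $I^j=[0,1]^j$ in the obvious way. We write $K^{(j)}$ for the $j$-skeleton, and $K'$ for the subdivision of every $j$-face into $R^j$ equal cubes. A construction on cubes is \emph{natural} if it is compatible with inclusions of faces.

A \emph{model} consists of the following data.
\begin{itemize}
\item[(M1)] Natural spaces $E(I^j)$ for $0\le j\le n$. They define $E(K)$ for every cubical complex $K$ by gluing. For $j\le k$ we require $E(I^j)=I^j$. For $j>k$, the space $E(I^j)$ is obtained from $E(\partial I^j)$ by attaching finitely many cells, of dimensions in $[j+1,q_0]$. We call these the \emph{relative cells}.
\item[(M2)] Natural maps $s:E(Q)\to E(Q')$ for $Q=I^j$, equal to the identity for $j\le k$. For $j>k$, the map of relative CW complexes
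$$
s:\bigl(E(Q),E(\partial Q)\bigr)\longrightarrow\bigl(E(Q'),E(Q'^{(j-1)})\bigr)
$$
is cellular. On chains it sends each relative cell to the sum of its $R^j$ copies.
\end{itemize}
Since cubes are convex, there is a projection $E(K)\to K$, unique up to homotopy, that maps $E(Q)$ into $Q$ for every face $Q$.

\begin{proposition}\label{realize}
Given a model, every composition $\Sph^m\to E(K)\to K$ is homotopic to a $C^1$ map of rank at most $k$ with values in $K$.
\end{proposition}

The $C^1$ maps of rank at most $k$ with values in $K$ form a sheaf on the category of smooth manifolds. Let $\X(K)$ be its classifying space. Homotopy classes of maps $M\to\X(K)$ correspond to $C^1$ maps $M\to K$ of rank at most $k$, modulo homotopies $M\times\R\to K$ of the same kind that are stationary near the ends. The same holds relative to a closed set near which the maps are constant \cite[Proposition 2.17]{MW}.

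The space $\X(K)$ is functorial for affine maps, and it has a natural evaluation map to $K$. Linear contraction shows that $\X(I^j)$ is contractible for $j\le k$, and simply connected for every $j$.

Let $A_\tau:I^j\to I^j$ be the $R^j$ affine maps onto the small cubes $\tau$, and put $A=\sum_\tau(A_\tau)_*$.

\begin{lemma}\label{kaufman}
Let $j>k$. The endomorphism $1-A$ of $\pi_q\X(I^j)$ is injective if $j\le q<q_0$, and surjective if $j<q\le q_0$.
\end{lemma}

\begin{proof}
Let $g:\Sph^q\to I^j$ be a $C^1$ map of rank at most $k$ with $[g]=A[g]$. In the unit ball $B\subset\R^{q+1}$ choose $R^j$ disjoint balls $B_\tau=\omega_\tau(B)$, where $\omega_\tau$ is a translation composed with scaling by $2/R$. Let $\Omega$ be the complement in $B$ of their interiors.

In $\Omega$ the outer sphere is homotopic to the sum of the inner ones. So there is a $C^1$ map $u_0:\Omega\to I^j$ of rank at most $k$ whose restrictions to the boundary spheres represent $[g]$ and the classes $(A_\tau)_*[g]$. Inserting homotopies in collars, we arrange that for $|x|$ close to $1$,
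$$
u_0(x)=g(x/|x|)\quad(|x|\le1),\qquad
u_0(\omega_\tau x)=A_\tau g(x/|x|)\quad(|x|\ge1).
$$

Define $u$ recursively by
\begin{equation}\label{recursion}
u|_\Omega=u_0,\qquad u\circ\omega_\tau=A_\tau\circ u.
\end{equation}
It is $C^1$ outside a Cantor set. A ball of generation $t$ has radius $(2/R)^t$, is mapped into a cube of side $R^{-t}$, and satisfies $|du|\le2^{-t}\sup|du_0|$ there. In particular $u$ extends continuously to the Cantor set.

Let $x$ lie in the Cantor set, and let $t$ be the last generation in which $x$ and another point $y$ share a ball. Then $|x-y|\ge\delta(2/R)^t$ for a constant $\delta>0$. Hence $|u(x)-u(y)|/|x-y|$ is at most a constant times $2^{-t}$. So $du(x)=0$, and $du$ is continuous. The map $u$ has rank at most $k$ and extends $g$, which proves $[g]=0$.

For surjectivity, choose the balls $B_\tau$ in $\R^q$ instead. Let $y\in\pi_q\X(I^j)$ and fix $w\in I^j$. Represent $y$ by a map $u_0$ on $B$ that equals $w$ near $\partial B$ and equals $A_\tau w$ near each $B_\tau$. Then \eqref{recursion} defines, as before, a $C^1$ map $u$ of rank at most $k$. It is constant near $\partial B$, and $[u]=y+A[u]$.
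\end{proof}

\begin{proof}[Proof of Proposition~\ref{realize}]
It suffices to construct natural maps $\rho:E(Q)\to\X(Q)$. They glue to a map $E(K)\to\X(K)$, whose composition with evaluation is a projection.

Write $\rho':E(Q')\to\X(Q)$ for the map glued from the copies of $\rho$ on the faces of $Q'$. We construct $\rho$ together with natural homotopies $\rho\simeq\rho's$. The induction is on $j=\dim Q$, and then on the dimension $i$ of the relative cells. For $j\le k$ there is no obstruction.

Let $j>k$. Suppose that $\rho$ and the homotopy are defined on the union $Y$ of $E(\partial Q)$ and the relative cells of dimension less than $i$. Then $\rho'$ is defined on the corresponding subspace $Y'\subset E(Q')$, and $s(Y)\subset Y'$.

Let $\phi$ be the attaching map of a relative $i$-cell, and let $\phi_\tau$ be its copies. The space $Y'$ is simply connected. By (M2) and the relative Hurewicz theorem,
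$$
[s\phi]=\sum_\tau[\phi_\tau]\quad\text{in }\pi_{i-1}Y'.
$$
Hence $[\rho\phi]=A[\rho\phi]$. As $i-1\ge j$, Lemma~\ref{kaufman} gives $[\rho\phi]=0$. So $\rho$ extends over all relative $i$-cells.

The obstruction to extending the homotopy over one of these cells lies in $\pi_i\X(Q)$. Changing $\rho$ on this cell by $x\in\pi_i\X(Q)$ changes the obstruction by $\pm(1-A)x$. By (M2), it does not affect the obstructions of the other $i$-cells. Since $i>j$, Lemma~\ref{kaufman} allows us to make every obstruction zero.
\end{proof}

\section{Proof of Theorem~\ref{upper}}\label{sec:upper}

We first write down the suspension spectrum of the desired model. We then use the vanishing of $a^c\theta(\alpha)$ to desuspend it.

Put $m=n+d$ and $c=e(\alpha)$. By \eqref{criterion},
\begin{equation}\label{cases}
c=0\qquad\text{or}\qquad n+c\le2k+1.
\end{equation}
The functors $D_c$ commute with filtered colimits. So there are a finite skeleton $\Phi$ of $\bH$ and a lift $\bar\alpha:\Sph^d\to\Phi$ of $\alpha$ such that $a^c\theta_\Phi\bar\alpha=0$. Fix a lift of $\theta_\Phi\bar\alpha$ to
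\begin{equation}\label{smalllift}
\Sigma\bigl(S(c\sigma)_+\wedge N\widetilde\Phi\bigr)_{hG}.
\end{equation}

Choose $b>d$ so that the cells of $\Phi$ have dimensions in $[1,b]$. Since $\pi_d^s$ is finite, $b$ can be taken to depend only on $d$. Put
$$
\ell=2k-b-1,\qquad q_0=\max\{m,2k\}+1.
$$
If the constant $C$ in the theorem is large, then $\ell>k\ge2$, $n\ge d+2$, and
\begin{equation}\label{range}
q_0\le k+\ell-2.
\end{equation}
Choose $R$ as in Section~\ref{sec:models}.

For a CW complex $K$ write $W=K^{(k)}$ and $V=K/W$. Define three spectra by pushouts:
\begin{gather*}
Z_0(K)=W_+\cup_{W_+\wedge\Sph^d}(K_+\wedge\Sph^d),\qquad
Z_1(K)=W_+\cup_{W_+\wedge\Phi}(K_+\wedge\Phi),\\
Z(K)=Z_0(K)\cup_{Z_0(K^{(\ell)})}Z_1(K^{(\ell)}).
\end{gather*}
There are maps $Z_0\to Z\to Z_1\to K_+\to\bS$, so all three are augmented. They are functorial for cellular maps, in particular for $K\to K'$. On a cubical complex they are glued from their values on the faces. We have
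\begin{equation}\label{layers}
Z(I^j)/Z(\partial I^j)=
\begin{cases}
\Sph^j,&j\le k,\\
\Sph^j\wedge\Phi,&k<j\le\ell,\\
\Sph^j\wedge\Sph^d,&j>\ell.
\end{cases}
\end{equation}

The map $Z\to Z_1$ is $(\ell+1)$-connected. If $K$ is $(k-1)$-connected, so are $\widetilde Z(K)$ and $\widetilde Z_1(K)$. In that case
$$
\Lambda(K)=D\widetilde Z_1(K)
$$
is $(2k-1)$-connected.

\begin{lemma}\label{null}
The composition $Z(K)\to Z_1(K)\xrightarrow{\theta}\Sigma\Lambda(K)$ has a null-homotopy that is natural in the cubical complex $K$ and is compatible with the subdivision maps $Q\to Q'$ of cubes.
\end{lemma}

\begin{proof}
We use the following observation twice. Let $Y\to Y^*$ be a map of functors that commutes with subdivision. Suppose that $Y(K)$ is glued from the $Y(Q)$, and that $Y(Q)$ is obtained from $Y(\partial Q)$ by attaching cells of dimension less than $q$. Suppose also that $Y^*(Q)$ and $Y^*(Q')$ are $q$-connected. Then the map has a null-homotopy of the required kind.

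Indeed, construct a null-homotopy on cubes by induction on cells, and glue it to get one for every $K$. The two resulting null-homotopies of $Y(Q)\to Y^*(Q')$ differ by a natural map $\Sigma Y(Q)\to Y^*(Q')$. This map is naturally null by the same induction. The argument also applies to $G$-spectra when the cells are free.

Now $Z_1(K)$ is a colimit of copies of the augmented spectra $\Phi$ and $\bS$, and $\widetilde{\bS}=0$. By naturality of $\theta$, the restriction of our map to $Z_0(K)$ is the composition
$$
Z_0(K)\to V\wedge\Sph^d
\xrightarrow{1\wedge\theta_\Phi\bar\alpha}V\wedge\Sigma D\widetilde\Phi
\to\Sigma D(V\wedge\widetilde\Phi)\to\Sigma\Lambda(K).
$$
The third arrow is induced by the diagonal $V\to V\wedge V$. By the lift to \eqref{smalllift}, it suffices, on $Z_0(K)$, to give a null-homotopy of the equivariant map
\begin{equation}\label{diag}
V\wedge S(c\sigma)_+\longrightarrow V\longrightarrow V\wedge V.
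\end{equation}

If $c=0$, the source is a point. Otherwise, by \eqref{cases}, it consists of free cells of dimension at most $n+c-1\le2k$. The target is $(2k+1)$-connected, so the observation applies.

Our map now factors through
$$
Z(K)/Z_0(K)=(K^{(\ell)}/K^{(k)})\wedge(\Phi/\Sph^d).
$$
This spectrum has cells of dimension at most $\ell+b<2k$. On cubes and their subdivisions, $\Sigma\Lambda$ is $2k$-connected. Apply the observation again.
\end{proof}

The null-homotopy splits the fiber of $Z(K)\to\Sigma\Lambda(K)$ as $Z(K)\oplus\Lambda(K)$. Thus we get maps
\begin{equation}\label{split}
\Sigma_+^\infty\Omega_1^\infty Z(K)\xrightarrow{\ \nu\ }T(Z(K))\longrightarrow Z(K)\oplus\Lambda(K).
\end{equation}
Let $h:\Omega_1^\infty Z(K)\to\Omega^\infty\Lambda(K)$ be adjoint to the second component, and let $F(K)$ be the fiber of $h$ over $0$.

These spaces are natural in $K$, and they come with natural maps $F(Q)\to F(Q')$. The first component of \eqref{split} gives a map $\Sigma^\infty_+F(K)\to Z(K)$ compatible with this structure.

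\begin{lemma}\label{excision}
If $K$ is $(k-1)$-connected, then $F(K)$ is $(k-1)$-connected and the map $\Sigma_+^\infty F(K)\to Z(K)$ is $(k+\ell)$-connected.
\end{lemma}

\begin{proof}
We omit $K$ from the notation. A vertex splits the augmentation of $Z$, so $B=\Omega_1^\infty Z\simeq\Omega^\infty\widetilde Z$ is $(k-1)$-connected. Since $\Lambda$ is $(2k-1)$-connected, $F$ is $(k-1)$-connected too.

The first map in \eqref{split} is $3k$-connected by Lemma~\ref{quadratic}. The second has the same cofiber as $D\widetilde Z\to D\widetilde Z_1$, so it is $(k+\ell+1)$-connected.

By Ganea's theorem \cite{ganea}, the fiber of $B/F\to\Omega^\infty\Lambda$ is the join of $F$ with the loop space of $\Omega^\infty\Lambda$. This join is $(3k-1)$-connected. Hence $\Sigma^\infty(B/F)\to\Lambda$ is $3k$-connected. The lemma follows by comparing the cofiber sequences
$$
\Sigma_+^\infty F\to\Sigma_+^\infty B\to\Sigma^\infty(B/F)
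\qquad\text{and}\qquad
Z\to Z\oplus\Lambda\to\Lambda.\qedhere
$$
\end{proof}

\begin{lemma}\label{model}
There is a model $E$ with natural maps $E(K)\to F(K)$ such that $\Sigma_+^\infty E(K)\to Z(K)$ is an equivalence. If $K$ is $(k-1)$-connected, then $E(K)\to F(K)$ is $(k+\ell-1)$-connected.
\end{lemma}

\begin{proof}
Let $Q=I^j$. For $j\le k$ both $F(Q)$ and $F(Q')$ are contractible, and we take $E(Q)=Q$.

Let $j>k$, and assume that $E(\partial Q)$ has been constructed. It is simply connected and maps to $F(Q)$. By Lemma~\ref{excision}, the homology of the pair $(F(Q),E(\partial Q))$ agrees with that of \eqref{layers} in degrees below $k+\ell$. The homology of \eqref{layers} is finitely generated and is concentrated in degrees from $j+1$ to $q_0-1$.

Using the relative Hurewicz theorem, attach cells to $E(\partial Q)$ for the generators and the relations of these groups, as in \cite[Proposition 4C.1]{hatcher}. This is possible by \eqref{range}. We get a space $E(Q)$ as in (M1), and a map $E(Q)\to F(Q)$ for which $\Sigma_+^\infty E(Q)\to Z(Q)$ is an equivalence.

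By gluing, $\Sigma_+^\infty E(K)\to Z(K)$ is an equivalence for all $K$. If $K$ is $(k-1)$-connected, Lemma~\ref{excision} shows that $E(K)\to F(K)$ is an isomorphism on homology below degree $k+\ell$. Both spaces are simply connected, so the map is $(k+\ell-1)$-connected.

It remains to construct $s$. By \eqref{range} and induction on $j$, we can lift
$$
E(Q)\longrightarrow F(Q)\longrightarrow F(Q')
$$
through $E(Q')\to F(Q')$, extending the lift already chosen on $E(\partial Q)$. The lift is compatible with $Z(Q)\to Z(Q')$.

On the quotients \eqref{layers}, the latter map is the pinch map of $\Sph^j$ onto a wedge of $R^j$ spheres, smashed with $\Phi$ or $\Sph^d$. After cellular approximation, the relative chain map of $s$ is therefore chain homotopic to the one prescribed in (M2).

The relative skeleta of $(E(Q'),E(Q'^{(j-1)}))$ are simply connected. By the relative Hurewicz theorem, the chain homotopy can thus be realized, cell by cell, by a homotopy of $s$ relative to $E(\partial Q)$. After this homotopy (M2) holds, and we pass to the next value of $j$.
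\end{proof}

Now take $K=\partial I^{n+1}$. Let $S$ be the $n$-sphere with one $0$-cell and one $n$-cell, and let $S\to K$ be a homeomorphism sending the $0$-cell to a vertex. We have
$$
Z_0(S)=\bS\oplus\Sph^m,\qquad Z_1(S)=\bS\oplus(\Sph^n\wedge\Phi).
$$
The summand $\Sph^m$ gives a class $z\in\pi_m\Omega_1^\infty Z(K)$. Its image under $Z(K)\to K_+$ is $\alpha$. We claim that $h_*z=0$.

For $S$ we have $V=\Sph^n$. The map \eqref{diag} is null for this $V$, since $n+c-1<2n$. A null-homotopy defines, by the recipe above, a map
$$
h_S:\Omega_1^\infty Z_0(S)\to\Omega^\infty\Lambda(S).
$$
The two null-homotopies of $\Sph^n\wedge S(c\sigma)_+\to V(K)\wedge V(K)$ obtained from $S$ and from $K$ are homotopic. This is trivial if $c=0$. Otherwise the source has dimension at most $2k$ and the target is $(2k+1)$-connected.

Hence $h_S$ is compatible with $h$, and $h_*z$ comes from $\pi_m\Lambda(S)=\pi_mD(\Sph^n\wedge\Phi)$. This group is zero because $m<2n+2$. The claim is proved.

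So $z$ lifts to $\pi_mF(K)$, and by Lemma~\ref{model} and \eqref{range} it lifts to $\pi_mE(K)$. The projection $E(K)\to K$ and the map $Z(K)\to K_+$ agree stably. Indeed, cubes are contractible, so both are glued from the augmentations over the faces. Therefore the composition $\Sph^m\to E(K)\to K$ represents $\alpha$.

By Proposition~\ref{realize}, it is homotopic to a $C^1$ map of rank at most $k$ with values in $\partial I^{n+1}$. Composing with the radial projection onto a round sphere gives the required map. This proves Theorem~\ref{upper}, and with it Theorems~\ref{main} and~\ref{values}.\hfill$\Box$

\end{document}
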